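\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{\Large\bf The exact distribution of the maximum, and of first passage times, for an analytic Gaussian process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classical exact solutions of the first passage problem for Gaussian processes rely on an underlying Markov structure, or on the process having finite rank. We solve the problem for a process of infinite rank with real analytic paths, the Abel mean $Y(t)=\int_0^\infty e^{-s}W(ts)\,ds$ of Brownian motion. The barrier can be any line $a+bt$ with $a>0$, and the time horizon is arbitrary. Exact results for $Y$ were previously confined to crossings of the level zero. We find that the distribution function of the maximum is the Fredholm determinant of a truncated Laplace transform. The same law governs the maximum of any power series with centred i.i.d.\ coefficients of finite variance. The probability of never crossing the line is given by a Painlev\'e III transcendent, and coincides with the magnetisation profile of the scaled planar Ising model near a free boundary.
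\end{abstract}

\section{Introduction}
The one-sided barrier problem asks for the probability that a Gaussian process stays below a given level throughout an interval, or equivalently for the distribution of its maximum. It goes back to the work of Rice \cite{Ri45} and Slepian \cite{Sl62} on random noise. For Brownian motion $W$ the reflection principle gives the answer. It extends to linear barriers $a+bt$ as the Bachelier--L\'evy formula, and for $a,b>0$ the line is never crossed with probability $1-e^{-2ab}$ \cite{Do49}.

The list of other solved cases is short; see e.g.~\cite{DP96,AW09}. Most, such as Slepian's process \cite{Sh71} and integrated Brownian motion \cite{La91}, are reduced to a Markov process, and their paths have at most finitely many derivatives. The analytic examples, such as $\xi\cos t+\eta\sin t$, depend on finitely many Gaussian variables. For general smooth processes one has the Rice series, whose $n$-th term contains an unevaluated $n$-dimensional Gaussian integral \cite{AW02}, implicit formulas for the density \cite{DP96,AW08}, and approximations \cite{Si07}. To our knowledge the law of the maximum has not been found for any analytic Gaussian process whose finite dimensional distributions are non-degenerate.

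In this paper we find it for
\begin{equation}\label{Y}
Y(t)=\int_0^\infty e^{-s}W(ts)\,ds,\qquad \E\,Y(s)Y(t)=\frac{st}{s+t}.
\end{equation}
The paths are real analytic for $t>0$, and continuous at the origin with $Y(0)=0$. Up to a time change and a deterministic factor, $Y$ is the power series with independent standard real Gaussian coefficients. The lower tail of its maximum determines the decay exponent of the probability that a random polynomial has no real zeros \cite{DPSZ02,LS04}.

The closest earlier results concern the zeros of $Y$. These form a Pfaffian point process, as shown by Forrester \cite{Fo10} and by Matsumoto and Shirai \cite{MS13}. This has led to the value of the persistence exponent \cite{PS18,FTZ22}, and to a Painlev\'e VI evaluation of the probability that an interval is free of zeros \cite{DC26}. The law of the maximum requires the crossings of every level, and hence the zeros of a Gaussian function which is not centred.

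We show in Proposition \ref{Pmax} that for all $a,T>0$
\begin{equation}\label{max}
\Pr\Big(\max_{0\le t\le T}Y(t)<a\Big)=F\Big(\frac a{\sqrt T}\Big),\qquad
F(c):=\det\Big(I-\frac{e^{-xy}}{\sqrt\pi}\Big)_{L^2(c,\infty)},
\end{equation}
where an integral operator is denoted by its kernel. This comes from Proposition \ref{Pgen}, which is the analogue for $Y$ of the full Bachelier--L\'evy formula. The analogue of $1-e^{-2ab}$, obtained in Proposition \ref{Pline}, is
\begin{equation}\label{line}
\Pr\big(Y(t)<a+bt\ \text{for all }t\ge0\big)
=\det\Big(I-\frac{\mathrm K_0(x+y)+\mathrm K_1(x+y)}{\pi}\Big)_{L^2(2ab,\infty)}
\end{equation}
for $a,b>0$, with $\mathrm K_\nu$ the modified Bessel function. Proposition \ref{Ppain} expresses (\ref{line}) in terms of Painlev\'e III.

The reason for the solvability, explained in Section \ref{S2}, is that conditioning on a crossing preserves the family of linear barriers. When each crossing is counted with its sign, all the correlation functions turn out to be Pfaffians, and the resulting series can be summed. This is special to linear barriers. In particular it does not cover $c\sqrt t$ with $c\ne0$, which is a constant level for the stationary form of $Y$.

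\section{The crossings of a linear barrier}\label{S2}
\subsection{Conditioning on a crossing}
Put $t=e^{2u}$. Then $X(u)=-\sqrt{2/t}\,Y(t)$ is stationary with covariance $\sech(u-v)$, and
\[
Z(u):=\sqrt{2/t}\,\big(a+bt-Y(t)\big)=\ell(u)+X(u),\qquad \ell(u)=\sqrt2\,(ae^{-u}+be^u).
\]
Write $\varphi$ and $\Phi$ for the standard normal density and distribution function, and set $r=4ab$. We have $\ell''=\ell$ and $\ell^2-\ell'^2=2r$, so that $\varphi(\ell')=e^r\varphi(\ell)$. Also
\begin{equation}\label{add}
\ell(u)=\ell(v)\cosh(u-v)+\ell'(v)\sinh(u-v),
\end{equation}
and the same holds with $\ell$ and $\ell'$ interchanged. For $\ell=0$ the following is known from \cite{PV05,MS13}.

\begin{prop}\label{Pcond}
Let $u_1<\dots<u_n$ and $B(v)=\prod_{j=1}^n\tanh(v-u_j)$. The vector $(Z(u_1),\dots,Z(u_n))$ is non-degenerate, and its density at the origin is
\[
e^{r\lfloor n/2\rfloor}\prod_{j=1}^n\varphi(\ell(u_j))\Big/\prod_{i<j}\tanh(u_j-u_i).
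\]
Conditional on this vector being zero, $Z$ has the law of $B\cdot(\ell^{(n)}+X)$.
\end{prop}

\begin{proof}
Conditioning on $Z(u)=0$ perturbs the covariance by a term of rank one, giving
\[
\sech(v-w)-\sech(v-u)\sech(w-u)=\tanh(v-u)\tanh(w-u)\sech(v-w).
\]
By (\ref{add}) the mean becomes $\ell(v)-\sech(v-u)\ell(u)=\tanh(v-u)\ell'(v)$. This is the case $n=1$.

Since $\ell'$ is obtained from $\ell$ by $a\mapsto-a$, the step can be repeated. Given that the first $j-1$ values vanish, the density of $Z(u_j)$ at zero is therefore $\varphi(\ell^{(j-1)}(u_j))/\prod_{i<j}\tanh(u_j-u_i)$. Now take the product over $j$, and use $\varphi(\ell')=e^r\varphi(\ell)$ for each even $j$.
\end{proof}

\subsection{A Pfaffian formula for non-centred Gaussian moments}
For an antisymmetric $n\times n$ matrix $A$ and a column vector $g$, define
\[
\Pf(A;g)=\Pf A\quad(n\text{ even}),\qquad
\Pf(A;g)=\Pf\begin{bmatrix}0&g^T\\-g&A\end{bmatrix}\quad(n\text{ odd}),
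\]
with value $1$ for $n=0$. This changes sign when two labels are exchanged. The case $a=b=0$ of the next result is the Pfaffian--Hafnian identity of Ishikawa, Kawamuko and Okada \cite{IKO05}.

\begin{prop}\label{Ppf}
Let $a,b\in\mathbb R$, $m(x)=b+a/x$ and $\sigma(x,y)=(x-y)/(x+y)$. For distinct positive $x_1,\dots,x_n$, let $G_1,\dots,G_n$ be jointly Gaussian with means $m(x_j)$ and covariances $1/(x_i+x_j)$. Then
\begin{equation}\label{pf}
\prod_{i<j}\sigma(x_i,x_j)\;\E\prod_{j=1}^nG_j
=\Pf\Big(\sigma(x_i,x_j)\Big(\frac1{x_i+x_j}+m(x_i)m(x_j)\Big);\,m(x_j)\Big).
\end{equation}
\end{prop}

\begin{proof}
The cases $n\le2$ are immediate, so let $n\ge3$ and use induction. Write $w_S=\E\prod_{j\in S}G_j$. Gaussian integration by parts gives, for any $k\in S$,
\begin{equation}\label{wick}
w_S=m(x_k)w_{S\setminus k}+\sum_{l\in S\setminus k}\frac{w_{S\setminus\{k,l\}}}{x_k+x_l}.
\end{equation}
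Hence the difference $\Delta(x)$ of the two sides of (\ref{pf}) is a rational function of $x=x_1$. It is bounded at infinity, has at most a simple pole at $0$, and otherwise can have poles only at $-x_2,\dots,-x_n$. It vanishes at $x=x_2$ and $x=x_3$, since both sides do. If the poles at the $-x_j$ are absent then $\Delta=c_0+c_1/x$, and these two zeros force $\Delta=0$. By antisymmetry it is enough to treat $x=-y$, where $y=x_2$.

Let $R=\{3,\dots,n\}$ and $\Pi(x)=\prod_{k\in R}\sigma(x,x_k)$, and note that $\Pi(-y)\Pi(y)=1$. Two applications of (\ref{wick}) give
\begin{gather*}
w_{\{1,\dots,n\}}=\Big(\frac1{x+y}+m(x)m(y)\Big)w_R+U(x),\\
U(x)=\sum_{k\in R}\Big(\frac{m(x)}{y+x_k}+\frac{m(y)}{x+x_k}\Big)w_{R\setminus k}
+\sum_{\substack{k,l\in R\\ k\ne l}}\frac{w_{R\setminus\{k,l\}}}{(x+x_k)(y+x_l)}.
\end{gather*}
On the right of (\ref{pf}) only the entry with labels $1,2$ is singular at $x=-y$. By the induction hypothesis its coefficient in the Pfaffian is $\sigma_Rw_R$, where $\sigma_R=\prod_{3\le i<j}\sigma(x_i,x_j)$. So, up to terms regular at $x=-y$,
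\begin{equation}\label{sing}
\Delta(x)=\sigma_R\,\sigma(x,y)\Big\{\big(\Pi(x)\Pi(y)-1\big)\Big(\frac1{x+y}+m(x)m(y)\Big)w_R+\Pi(x)\Pi(y)U(x)\Big\}.
\end{equation}
The expression in braces is regular at $x=-y$, where its value is
\begin{equation}\label{val}
w_R\frac{\Pi'(-y)}{\Pi(-y)}+U(-y)=U(-y)-w_R\sum_{k\in R}\frac{2x_k}{x_k^2-y^2}.
\end{equation}
To compute $U(-y)$ we use
\begin{gather*}
\frac{m(-y)}{x_k+y}+\frac{m(y)}{x_k-y}=\frac{2x_k\,m(x_k)}{x_k^2-y^2},\\
\frac1{(x_k-y)(x_l+y)}=\frac1{x_k+x_l}\Big(\frac1{x_k-y}+\frac1{x_l+y}\Big),
\end{gather*}
and exchange $k$ and $l$ in the terms containing $1/(x_l+y)$. This gives
\[
U(-y)=\sum_{k\in R}\frac{2x_k}{x_k^2-y^2}\Big(m(x_k)w_{R\setminus k}+\sum_{l\in R\setminus k}\frac{w_{R\setminus\{k,l\}}}{x_k+x_l}\Big).
\]
By (\ref{wick}) each bracket equals $w_R$. Thus (\ref{val}) vanishes, which cancels the simple pole of $\sigma(x,y)$ in (\ref{sing}).
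\end{proof}

\subsection{The signed correlation functions}
From now on $a>0$, $b\in\mathbb R$ and $J=(-\infty,\tau)$ with $\tau=\frac12\log T$. We allow $T=\infty$ when $b>0$. In all these cases
\[
\omega=\varphi(\ell)\,(1+|\ell|+|\ell'|)
\]
is integrable on $J$.

By Bulinskaya's lemma the zeros of $Z$ are almost surely simple. Let $N_\pm$ be the number of zeros in $J$ at which $\pm Z'>0$, and put
\[
\Xi(z)=\E\big[(1+z)^{N_+}(1-z)^{N_-}\big].
\]
As $Y(0)<a$, the first zero has $Z'<0$, so $N_-=0$ only if there are no zeros at all. Thus
\begin{equation}\label{Xi1}
\Xi(1)=\Pr\big(Y(t)<a+bt\ \text{for }0\le t<T\big).
\end{equation}
For finite $T$, including the endpoint does not change this probability.

We will expand $\Xi$ by the Kac--Rice formula. For the complex Gaussian power series this formula was applied at a non-zero level in \cite{FI19}, where the determinantal structure of the zeros is found to be lost. Here the Pfaffian structure survives. Define
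\begin{align*}
g(u)&=\varphi(\ell(u))\,\ell'(u),\\
A(u,v)&=e^r\varphi(\ell(u))\varphi(\ell(v))\tanh(u-v)\big(\sech(u-v)+\ell(u)\ell(v)\big).
\end{align*}

\begin{prop}\label{Pser}
The function $\Xi$ is entire, and
\begin{equation}\label{ser}
\Xi(z)=\sum_{n=0}^\infty z^n\int_{u_1<\dots<u_n<\tau}\Pf\big(A(u_i,u_j);g(u_j)\big)\,du_1\cdots du_n .
\end{equation}
\end{prop}

\begin{proof}
Apply the Kac--Rice formula \cite[Theorems 1 and 2]{AW08} to the field $(Z(u_1),\dots,Z(u_n))$ on the open set $u_1<\dots<u_n<\tau$. The field is Gaussian, smooth and non-degenerate, with almost surely non-singular zeros, as required. The formula states that the ordered $n$-tuples of zeros have intensity equal to the density of the field at the origin, times the conditional mean of $\prod_j|Z'(u_j)|$. It allows bounded continuous weights, and so by dominated convergence also the weight $\prod_j\sgn Z'(u_j)$, which removes the absolute values.

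By Proposition \ref{Pcond}, under the conditioning we may put $Z'(u_j)=B'(u_j)(\ell^{(n)}+X)(u_j)$. Since $\prod_jB'(u_j)=\prod_{i\ne j}\tanh(u_i-u_j)$, the signed intensity is
\begin{equation}\label{sig}
e^{r\lfloor n/2\rfloor}\prod_j\varphi(\ell(u_j))\prod_{i<j}\tanh(u_i-u_j)\;\E\prod_j(\ell^{(n)}+X)(u_j).
\end{equation}
The unsigned intensity is the same with every factor replaced by its absolute value. H\"older's inequality and $(\E|X(u)|^n)^{1/n}\le\sqrt n$ then give
\[
\E\binom{N_++N_-}{n}\le\frac{n^{n/2}}{n!}\Big(e^{|r|}\int_J\omega\Big)^n .
\]
So $\E(1+|z|)^{N_++N_-}<\infty$ for all $z$. We may therefore expand the product of $1+z\sgn Z'(u)$ over the zeros and average term by term. The coefficient of $z^n$ is the integral of (\ref{sig}).

It remains to identify (\ref{sig}) with the Pfaffian in (\ref{ser}). With $x_j=e^{2u_j}$ we have $\sigma(x_i,x_j)=\tanh(u_i-u_j)$, and the variables $\sqrt{2x_j}\,G_j$ have the joint law of the $(\ell+X)(u_j)$. For $n$ even the claim is thus Proposition \ref{Ppf}.

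For $n$ odd we use Proposition \ref{Ppf} with $a\mapsto-a$. This gives the required Pfaffian, but with $\ell'(u_i)\ell'(u_j)$ in place of $\ell(u_i)\ell(u_j)$. However
\[
\tanh(u-v)\big(\ell(u)\ell(v)-\ell'(u)\ell'(v)\big)=\ell'(u)\ell(v)-\ell(u)\ell'(v),
\]
both sides being $2r\sinh(u-v)$. The two matrices therefore differ by adding multiples of the bordering row and column to the other rows and columns, which leaves the Pfaffian unchanged.
\end{proof}

\section{First passage in a finite time interval}
\subsection{A general linear barrier}
The kernels $M$ whose determinants we take are continuous, with $\sup_u|M(u,v)|$ integrable in $v$. They can thus be regarded as bounded kernels on a finite measure space, and $\det(I+M)$ is defined by Fredholm's series. We use the classical facts that this determinant is multiplicative, and that it is determined by the traces $\Tr M^k$, $k\ge1$. We write $f\otimes g$ for the kernel $f(u)g(v)$, and introduce the symmetric kernel
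\[
K(u,v)=2\varphi(\ell'(u))\,\varphi(\ell(v))\sech(u-v).
\]

\begin{prop}\label{Pgen}
With $f_z=1-z\big(1-\Phi(\ell)+\Phi(\ell')\big)$, and determinants taken on $J$,
\begin{equation}\label{gen}
\Xi(z)^2=\det\big(I-z^2K+2z\,f_z\otimes g\big).
\end{equation}
In particular
\[
\Pr\big(Y(t)<a+bt\ \text{for }0\le t<T\big)
=\det\Big(I-K+2\big(\Phi(\ell)-\Phi(\ell')\big)\otimes g\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
We begin with a matrix identity. Let $C$ be antisymmetric of even order, with principal submatrices $C_S$. Put $Q_{ij}=(-1)^{i+j+1}\sgn(j-i)$. The expansion of the Pfaffian of a sum \cite[Lemma 4.2]{St90} gives $\Pf(Q+C)=\sum_{|S|\ \rm even}\Pf C_S$. In particular $\det Q=1$, and direct multiplication shows that $Q^{-1}=E$, where $E_{ij}=\sgn(i-j)$. Hence, with $\mathbf 1$ the vector of ones,
\begin{equation}\label{disc0}
\Big(\sum_{|S|\ \rm even}\Pf C_S\Big)^2=\det(I+EC)=\det\big(I+(E+\mathbf 1\mathbf 1^T)C\big).
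\end{equation}
For the last step, note that for generic $C$ the rank one term multiplies the determinant by $1+\mathbf 1^TC(I+EC)^{-1}\mathbf 1$. This equals $1$, because $C(I+EC)^{-1}$ is antisymmetric.

The matrix $E+\mathbf 1\mathbf 1^T$ is lower triangular, with $1$ on the diagonal and $2$ below it. Let $D$ be the $p\times p$ matrix of this form, with $p$ odd. For a $p\times p$ antisymmetric matrix $\mathsf A$ and a vector $\mathsf g$, take
\[
C=\begin{bmatrix}0&z\mathsf g^T\\-z\mathsf g&z^2\mathsf A\end{bmatrix}.
\]
The last matrix in (\ref{disc0}) then has top left entry $1$, and passing to the Schur complement gives
\begin{equation}\label{disc}
\Big(\sum_{S\subset\{1,\dots,p\}}z^{|S|}\Pf(\mathsf A_S;\mathsf g_S)\Big)^2
=\det\big(I+z^2D\mathsf A+z(2\cdot\mathbf 1+zD\mathsf g)\mathsf g^T\big).
\end{equation}

Now let $u_1<\dots<u_p$ be a grid of mesh $\delta$ on a compact subinterval of $J$, and put $\mathsf A_{ij}=\delta^2A(u_i,u_j)$ and $\mathsf g_j=\delta g(u_j)$. Expand the determinant in (\ref{disc}) in principal minors. The terms of each order on either side are then Riemann sums. Let $\delta\to0$, and then let the subinterval increase to $J$. Since $|g|\le\omega$ and $|A(u,v)|\le e^r\omega(u)\omega(v)$, Hadamard's inequality bounds the terms of order $n$ by $c^nn^{n/2}/n!$ for a constant $c$. Both limits can therefore be taken term by term. By (\ref{ser}) we obtain $\Xi(z)^2=\det(I+M)$, where
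\begin{equation}\label{M}
M(u,v)=2z^2\int_{-\infty}^uA(w,v)\,dw+2z\Big(1+z\int_{-\infty}^ug(w)\,dw\Big)g(v).
\end{equation}

Both integrals can be evaluated. First, $g$ is the derivative of $\Phi(\ell)$. Second, (\ref{add}) gives $\ell'(u)\sech(u-v)-\ell'(v)=\ell(v)\tanh(u-v)$, from which
\begin{equation}\label{der}
A(u,v)=-\frac{\partial}{\partial u}\Big(\frac12K(u,v)+\Phi(\ell'(u))\,g(v)\Big).
\end{equation}
As $u\to-\infty$ we have $\ell\to\infty$ and $\ell'\to-\infty$, so $\Phi(\ell)\to1$ and the bracket in (\ref{der}) tends to zero. Substituting in (\ref{M}) gives (\ref{gen}), and the final statement follows from (\ref{Xi1}).
\end{proof}

\subsection{The distribution of the maximum}
For $b=0$ the determinant in (\ref{gen}) is a perfect square. The factorisation is of the type found by Ferrari and Spohn \cite{FS05} for the Airy kernel. In what follows $V$ is the kernel on $(0,\infty)$ with $V(x,y)=1$ for $y<x$, and $0$ otherwise.

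\begin{prop}\label{Pmax}
For $b=0$ and $c=a/\sqrt T$ we have
\[
\Xi(z)=\det\big(I-z\pi^{-1/2}e^{-xy}\big)_{L^2(c,\infty)}.
\]
In particular (\ref{max}) holds.
\end{prop}

\begin{proof}
Use the variable $x=\tau-u\in(0,\infty)$. Then $\ell=-\ell'=\lambda_x$, where $\lambda_x=\sqrt2\,ce^x$. Set
\[
h(x)=2\lambda_x\varphi(\lambda_x)=\frac{2c}{\sqrt\pi}\exp(x-c^2e^{2x}),\qquad H(x,y)=h(x+y).
\]
We have $2g=-h$. Also $(H1)(x)=2(1-\Phi(\lambda_x))$, so that $f_z=(I-zH)1$. Finally
\[
H^2(x,y)=\frac{2\lambda_x\lambda_y}{\pi}\int_0^\infty e^{2s}e^{-(\lambda_x^2+\lambda_y^2)e^{2s}/2}\,ds
=\frac{4\lambda_x\lambda_y\varphi(\lambda_x)\varphi(\lambda_y)}{\lambda_x^2+\lambda_y^2},
\]
which is $K$. Thus (\ref{gen}) reads
\[
\Xi(z)^2=\det(I-zH)\,\det\big(I+z(H-1\otimes h)\big).
\]

Let $\dot H(x,y)=h'(x+y)$. Then $V\dot H=H-1\otimes h$ and $\dot HV=-H$. Since $\dot H$ is integrable on $(0,\infty)^2$, Fubini's theorem gives $\Tr(V\dot H)^k=\Tr(\dot HV)^k$ for all $k$. The two factors are therefore equal. As $\Xi$ is entire with $\Xi(0)=1$, it follows that $\Xi(z)=\det(I-zH)$. The substitution $\xi=ce^{2x}$, $\eta=ce^{2y}$ turns $H$ into the kernel $h(x+y)/(2\sqrt{\xi\eta})=\pi^{-1/2}e^{-\xi\eta}$ on $(c,\infty)$.
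\end{proof}

The function $F$ enters the theory of random power series both as an exact probability and as a limit law. The second statement below is the counterpart for Abel sums of the Erd\H{o}s--Kac theorem on the maximum of partial sums.

\begin{prop}
Let $\xi_0,\xi_1,\dots$ be i.i.d.\ with mean zero and variance one, and let $\mu,c>0$. If the $\xi_j$ are Gaussian, then
\[
\Pr\Big(\sum_{j\ge0}(\mu+\xi_j)x^j>0\ \text{for all }0\le x<1\Big)=F(\mu/\sqrt2).
\]
For any law of the $\xi_j$,
\[
\lim_{\rho\to1^-}\Pr\Big(\sqrt{1-\rho}\,\max_{0\le x\le\rho}\sum_{j\ge0}\xi_jx^j<c\Big)=F(c).
\]
\end{prop}

\begin{proof}
In the Gaussian case, comparing covariances shows that $(1-x)\sum_j\xi_jx^j$ has the law of $-\sqrt2\,Y\big(\frac{1-x}{1+x}\big)$. The first claim is then (\ref{max}) with $T=1$.

For the second, write $\rho=e^{-1/n}$ with $n\ge1$ real, and put $W_n(s)=n^{-1/2}\sum_{0\le j\le ns}\xi_j$. For $x=e^{-1/(nt)}$ with $0<t\le1$,
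\[
n^{-1/2}\sum_j\xi_jx^j=\int_0^\infty e^{-s}W_n(ts)\,ds.
\]
With the integral cut off at $s=L$, the supremum over $t$ converges in law by Donsker's theorem. By Doob's inequality the supremum of the modulus of the remainder has mean at most $2\int_L^\infty e^{-s}\sqrt{s+1}\,ds$, and the same bound holds for $W$. Let $L\to\infty$, and use $n(1-\rho)\to1$, (\ref{max}) and the continuity of $F$.
\end{proof}

\section{The probability of never crossing a line}
\subsection{A Bessel kernel}
Now let $a,b>0$ and $T=\infty$. After a translation of $u$ we have $\ell=\sqrt{2r}\cosh u$. The probability (\ref{Xi1}) thus depends only on $r=4ab$, and we denote it by $P(r)$. For $u,v>0$ put
\begin{equation}\label{Ke}
K^{\rm e}(u,v)=K(u,v)+K(u,-v)=\frac{4\cosh u\cosh v}{\pi(\cosh2u+\cosh2v)}\,e^{-r(\cosh2u+\cosh2v)/2}.
\end{equation}

\begin{prop}\label{Pline}
We have $\Xi(z)=\det(I-z^2K^{\rm e})_{L^2(0,\infty)}$. In particular (\ref{line}) holds.
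\end{prop}

\begin{proof}
Split functions on $\mathbb R$ into even and odd parts. Since $g$ is odd and $K(-u,-v)=K(u,v)$, the operator in (\ref{gen}) maps even functions to even functions, and so is block triangular. The odd part of $f_z$ is $-z(\Phi(\ell')-\frac12)$. Hence, on $(0,\infty)$,
\begin{gather*}
\Xi(z)^2=\det(I-z^2K^{\rm e})\det(I-z^2K^{\rm o}),\\
K^{\rm o}(u,v):=K(u,v)-K(u,-v)+\big(4\Phi(\ell'(u))-2\big)g(v).
\end{gather*}

Let $A^{\rm e}(u,v)=A(u,v)+A(u,-v)$. From (\ref{der}) and the symmetries $A(v,u)=A(-u,-v)=-A(u,v)$ we get
\[
\partial_uK^{\rm e}(u,v)=-2A^{\rm e}(u,v),\qquad \partial_uK^{\rm o}(u,v)=2A^{\rm e}(v,u).
\]
Moreover $K^{\rm e}(u,v)\to0$ as $u\to\infty$, and $K^{\rm o}(0,v)=0$. Therefore $K^{\rm e}=2V^TA^{\rm e}$ and $(K^{\rm o})^T=2A^{\rm e}V^T$. As $A^{\rm e}$ is integrable on $(0,\infty)^2$, the powers of $K^{\rm e}$ and $K^{\rm o}$ have equal traces. The two determinants agree, and $\Xi(0)=1$ fixes the square root.

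To obtain (\ref{line}), write
\[
K^{\rm e}(u,v)=\int_{r/2}^\infty\gamma_x(u)\gamma_x(v)\,dx,\qquad \gamma_x(u)=\frac2{\sqrt\pi}\cosh u\;e^{-x\cosh2u}.
\]
Interchanging the two Hilbert--Schmidt factors gives the kernel on $(r/2,\infty)$
\[
\int_0^\infty\gamma_x(u)\gamma_y(u)\,du=\frac1\pi\int_0^\infty(1+\cosh\theta)e^{-(x+y)\cosh\theta}\,d\theta,
\]
which is that in (\ref{line}).
\end{proof}

\begin{remark}
In the variable $\theta=2u$, the kernel (\ref{Ke}) is the one in Bariev's formula \cite{Ba79} for the planar Ising model with a free boundary, in the scaling limit from below the critical temperature. See \cite[eqs.~(3.5), (3.6)]{KLM96}, and Appendix A there for the Bessel form. Thus $P(4ab)$ is the ratio of the local magnetisation, at scaled distance $2ab$ from the boundary, to its bulk value.
\end{remark}

\subsection{Evaluation in terms of Painlev\'e III}
On $L^2(\mathbb R)$ the operator $K$ is positive, with trace $\mathrm K_0(r)/\pi$. Its norm is at most $e^{-r}$, since $\int\sech u\,du=\pi$. So we can define
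\[
\psi(r)=\log\det(I+K)-\log\det(I-K).
\]
This is the Painlev\'e III function of McCoy, Tracy and Wu \cite{MTW77} at the Ising value of their parameter. It satisfies
\begin{equation}\label{sg}
\psi''+\frac1r\psi'=\frac12\sinh2\psi,\qquad \psi(r)\sim\frac2\pi\mathrm K_0(r)\quad(r\to\infty).
\end{equation}

\begin{prop}\label{Ppain}
For $r>0$,
\begin{equation}\label{P3}
P(r)=\exp\Big(-\frac{\psi(r)}4-\frac18\int_r^\infty\Big[s\big(\psi'(s)^2-\sinh^2\psi(s)\big)+2\big(e^{\psi(s)}-1\big)\Big]ds\Big).
\end{equation}
\end{prop}

\begin{proof}
The first half of the calculation is standard (see e.g.~\cite{TW96}). In the variable $t=e^{2u}$, and with $\alpha=a^2$, $\beta=b^2$, the kernel becomes
\[
K(s,t)=\frac{e_1(s)e_1(t)}{s+t},\qquad e_1(t)=\pi^{-1/2}e^{-\alpha/t-\beta t}.
\]
Put $e_2(t)=e_1(t)/t$, $\mathcal R=(I-K)^{-1}$ and $q=\langle e_1,\mathcal Re_2\rangle$. The conjugated kernel $K(s,t)\,t/s$ equals $e_2\otimes e_1-K$, so $e^\psi=1+q$.

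Next, $\partial_\beta K=-e_1\otimes e_1$, $\partial_\alpha K=-e_2\otimes e_2$ and $\partial_\alpha e_1=-e_2$. Hence
\[
\partial_\alpha\partial_\beta\log\det(I-K)=\partial_\alpha\langle e_1,\mathcal Re_1\rangle=-2q-q^2=1-e^{2\psi}.
\]
On functions of $r=4\sqrt{\alpha\beta}$ we have $\partial_\alpha\partial_\beta=4r^{-1}\partial_r\,r\partial_r$. Subtracting this equation from the corresponding one for $-K$ recovers (\ref{sg}). It also follows that
\begin{equation}\label{tau}
r\frac d{dr}\log\det(I-K)=-\frac r2\psi'+\frac{r^2}4\big(\psi'^2-\sinh^2\psi\big),
\end{equation}
because both sides vanish at infinity and have derivative $r(1-e^{2\psi})/4$.

Now take $\alpha=\beta=r/4$, so that $\partial_rK=-\frac14(e_1\otimes e_1+e_2\otimes e_2)$. The reflection $u\mapsto-u$ acts as $(\mathcal Pf)(t)=f(1/t)/t$. It commutes with $K$ and exchanges $e_1$ with $e_2$. By Proposition \ref{Pline}, $P(r)$ is the determinant of $I-K$ on the range of $\frac12(I+\mathcal P)$. Therefore
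\[
\frac d{dr}\log P=-\frac12\Tr\big((I+\mathcal P)\mathcal R\,\partial_rK\big)=\frac12\frac d{dr}\log\det(I-K)+\frac q4 .
\]
Substitute (\ref{tau}) and $q=e^\psi-1$, and integrate using $P(\infty)=1$.
\end{proof}

\begin{remark}
It is known \cite{MTW77} that $e^{-\psi}\sim\frac r2\log(1/r)$ as $r\to0^+$. Put $w=\frac r2e^\psi$ and $y=1+r\psi'$. Then $rw'=wy$, and (\ref{sg}) gives $ry'=w^2+O(r^3)$. Since $w\sim1/\log(1/r)$, the second equation shows that $y$ has a limit at $0$, and the first that the limit is zero. Hence $y\sim w$. The two equations also give $r(y^2-w^2)'=O(r^3)$, so $y^2-w^2=O(r^3)$ and $y-w=O(r^2)$. By (\ref{P3}),
\[
r\frac d{dr}\log P=\frac38+\frac{w-y}2+\frac{y^2-w^2}8+O(r)=\frac38+O(r).
\]
Thus $P(r)=Cr^{3/8}(1+O(r))$ for a constant $C>0$.

The barrier $\ell$ is small on an interval of length about $\log(1/r)$, so this agrees with the persistence exponent $3/8$ of $X$ found in \cite{PS18,FTZ22}. In the Ising model the same number is $\frac12-\frac18$, the difference between the surface and bulk magnetisation exponents.
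\end{remark}

\end{document}
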